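\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}
\newcommand{\Hn}{\mathbb{H}^n}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calP}{\mathcal{P}}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\osc}{osc}

\title{Rigidity of hyperbolic manifolds with geodesic boundary\\ beyond finite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $N_1$ and $N_2$ be complete hyperbolic $n$-manifolds with possibly empty geodesic boundary, $n\geqslant4$. Frigerio proved that if their volumes are finite, then every isomorphism $\pi_1(N_1)\to\pi_1(N_2)$ comes from an isometry. We prove the same for manifolds which are recurrent, or whose volume grows at a small enough exponential rate, provided each boundary component has finite volume. The groups need not be finitely generated, and no quasi-isometry is assumed. For isomorphisms respecting the peripheral subgroups, nothing is required of $N_2$ or of the boundary. The result fails in dimension $3$.

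\smallskip
\noindent MSC (2020): 53C24 (primary), 30F40 (secondary).
\end{abstract}

\noindent
Frigerio~\cite[Theorem 1.2]{Fr} extended Mostow--Prasad rigidity to finite-volume hyperbolic $n$-manifolds with geodesic boundary: for $n\geqslant4$, isomorphisms between their fundamental groups are induced by isometries. We show that finite volume can be replaced by much weaker conditions. The result also strengthens the boundaryless case: in dimension at least $4$, every complete hyperbolic manifold with ergodic geodesic flow, and every nilpotent cover of a closed one, is determined by its fundamental group.

The closest earlier results start from a map with some regularity. Sullivan~\cite{Su} allows volume growth $o(e^{(n-1)t})$, but needs a quasi-isometry. The refinements of Frigerio's theorem in~\cite{Fr2,BKM} concern quasi-isometries and quasisymmetric maps. In finite volume a boundary homeomorphism can be built from the isomorphism itself. In infinite volume it may not exist, so we argue differently.

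When the boundary is empty we use the barycentre maps of Douady--Earle~\cite{DE} and Besson--Courtois--Gallot~\cite{BCG}, modified so that they expand areas by a bounded factor. Composing the maps attached to an isomorphism and to its inverse gives a self-map which does not increase volume. We bound the volume it loses in a region by its distortion near the frontier of that region. The distortion must then vanish or grow exponentially, as in the inflexibility theorems for bi-Lipschitz deformations~\cite{McM,BB}. The bound comes from $L^2$ harmonic $2$-forms on totally geodesic $4$-planes. The counting argument is that of von Neumann dimension~\cite{CG}, and the use of $L^2$-Betti numbers to obtain isoperimetric inequalities for Kleinian groups is due to Bowen~\cite{Bo}.

Non-empty boundary is treated by doubling. To recognize the peripheral subgroups, we show that a splitting over one of them would give a non-geometric automorphism of the doubled group.

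\section{Preliminaries and statement}

By a \emph{hyperbolic manifold} we mean a connected, orientable, complete manifold of curvature $-1$ with possibly empty totally geodesic boundary. Its volume may be infinite. Except in Proposition~\ref{counter}, the dimension is $n\geqslant4$.

\paragraph{Faces and peripheral subgroups}
Write $N=\widetilde N/\Gamma$, where $\Gamma<\Iso^+(\Hn)$ is discrete and torsion-free, and $\widetilde N\subset\Hn$ is a convex set bounded by a locally finite family of disjoint hyperplanes, its \emph{faces}. The stabilizers $H_S<\Gamma$ of the faces $S$ are the \emph{peripheral} subgroups. As in~\cite{Fr}, an isomorphism of fundamental groups is \emph{geometric} if, up to conjugation, it is induced by an isometry.

\begin{rem}\label{inter}
For $S\neq S'$, the group $H_S\cap H_{S'}$ is trivial unless $S$ and $S'$ share an ideal point $p$, since otherwise it fixes their common perpendicular. If they do share $p$, no other face passes through $p$. The intersection is then the stabilizer of $p$ in $H_S$, and it contains no loxodromic element.
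\end{rem}

\paragraph{Narrow manifolds}
We call $N$ \emph{recurrent} if there are compactly supported Lipschitz functions $\chi_k:N\to[0,1]$, eventually equal to $1$ on each compact set, with $\int_N|d\chi_k|^2\to0$. For $\partial N=\emptyset$ this is equivalent to ergodicity of the geodesic flow~\cite{Su}. We also set
\[
\gr(N)=\liminf_{t\to\infty}\ t^{-1}\log\vol B(x_0,t).
\]
A constant $c_n\in(0,1]$, depending only on $n$, will be fixed in Section~\ref{empty}.

\begin{defn}
A hyperbolic $n$-manifold $N$ is \emph{narrow} if it is recurrent or $\gr(N)<c_n$.
\end{defn}

Manifolds of finite volume are narrow. So are the regular covers of compact manifolds whose deck group has subexponential growth.

\paragraph{Main result}

\begin{teo}\label{main}
Let $N_1,N_2$ be hyperbolic $n$-manifolds, $n\geqslant4$, with $N_1$ narrow, and let $\varphi:\pi_1(N_1)\to\pi_1(N_2)$ be an isomorphism. Assume one of the following:
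\begin{enumerate}
\item $N_2$ is narrow, and each component of $\partial N_1$ and $\partial N_2$ has finite volume;
\item the image under $\varphi$ of every peripheral subgroup is a peripheral subgroup.
\end{enumerate}
Then $\varphi$ is geometric.
\end{teo}

A finite-volume manifold has boundary of finite volume (see~\cite[Section 1]{Fr}), so case (1) contains Frigerio's theorem for $n\geqslant4$. Condition (2) is necessary for $\varphi$ to be geometric, and is vacuous if $\partial N_1=\emptyset$.

\begin{cor}
If $N$ is narrow and its boundary components have finite volume, then $\Iso(N)\cong\mathrm{Out}(\pi_1(N))$.
\end{cor}
\begin{proof}
The natural homomorphism is onto by Theorem~\ref{main}. An element of its kernel has a lift commuting with $\Gamma$. This lift preserves each face by Remark~\ref{inter}, so it is trivial by Lemma~\ref{double} below.
\end{proof}

\begin{cor}
Two closed hyperbolic $n$-manifolds, $n\geqslant4$, whose fundamental groups have isomorphic commutator subgroups are commensurable.
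\end{cor}
\begin{proof}
By Theorem~\ref{main} we may assume that the commutator subgroups coincide in $\Iso(\Hn)$. Their limit set is the whole sphere, so their normalizer is discrete. It contains both lattices, necessarily with finite index.
\end{proof}

\paragraph{Conventions}
The letters $c,C$ and the symbol $O(\cdot)$ refer to positive constants depending only on $n$. For a function $w$ on $\Hn$, we denote by $\overline w$ its convolution with a fixed smooth radial probability kernel supported in the unit ball. Functions and sets on a quotient of $\Hn$ are identified with their lifts.

Let $\nu_x$ be the visual probability measure at $x$, and let $b_\xi$ be the Busemann function of $\xi\in\partial\Hn$ vanishing at a base point $o$. Then
\[
d\nu_x(\xi)=e^{-(n-1)b_\xi(x)}d\nu_o(\xi),\qquad \nabla^2b_\xi=I-\nabla b_\xi\otimes\nabla b_\xi .
\]

\section{Some lemmas on barycentres}\label{bary}

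In this section $\rho:\Gamma\to\Gamma'$ is an isomorphism between discrete, torsion-free, non-elementary subgroups of $\Iso(\Hn)$.

\begin{lemma}
There is a $\nu_o$-measurable $\rho$-equivariant map $\xi\mapsto f_\xi$ from $\partial\Hn$ to the probability measures on the limit set of $\Gamma'$, such that $\int f_\xi\,d\nu_o(\xi)$ has no atoms.
\end{lemma}
\begin{proof}
A discrete group acts amenably on $(\partial\Hn,\nu_o)$, so there is an equivariant measurable map to the probability measures on any compact metrizable $\Gamma$-space~\cite[Section 4.3]{Zi}. Take such a map, and let $\mathcal Z$ be the countable $\Gamma'$-invariant set of atoms of $\int f_\xi\,d\nu_o$.

Partition the invariant set $Y=\{\xi:f_\xi(\mathcal Z)>0\}$ according to the finite subset of $\mathcal Z$ where the mass of $f_\xi$ is largest. The group $\Gamma$ permutes the countably many pieces. Their stabilizers are virtually abelian, hence act properly discontinuously off at most two points. So $\Gamma$ has a measurable fundamental domain in $Y$, up to a null set. On this domain replace $f_\xi$ by a fixed atomless probability measure on the limit set, and extend equivariantly.
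\end{proof}

\paragraph{The distortion function}
Let $\Ex_x$ denote expectation over a pair $(\xi,\xi')$ with law $d\nu_x(\xi)\,df_\xi(\xi')$, or over independent copies of this pair. Given $y\in\Hn$, put $\theta=\nabla b_\xi(x)$ and $\eta=\nabla b_{\xi'}(y)$. These are unit vectors, and $\theta$ is uniformly distributed. Define
\[
\eps(x)=\inf_{y,\,\mathcal O}\Ex_x|\eta-\mathcal O\theta|^2=\inf_{\psi\in\Iso(\Hn)}\Ex_x|\psi^{-1}\xi'-\xi|_x^2,
\]
where $\mathcal O:T_x\Hn\to T_y\Hn$ is a linear isometry and $|\cdot|_x$ is the chordal metric seen from $x$.

\begin{lemma}\label{dist}
The function $\eps\leqslant4$ is $\Gamma$-invariant, and $\eps(x')\leqslant e^{(n+1)d(x,x')}\eps(x)$. If $\eps$ vanishes, then $\rho$ is conjugation by an isometry. If $\Gamma'$ preserves a hyperplane, then $\eps\geqslant c$.
\end{lemma}
\begin{proof}
Invariance is clear. The inequality follows from $|\cdot|_{x'}\leqslant e^{d(x,x')}|\cdot|_x$ and $\nu_{x'}\leqslant e^{(n-1)d(x,x')}\nu_x$.

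Suppose $\eps(x)=0$ and let $\psi_k$ be a minimizing sequence. If it were unbounded, a subsequence of $\psi_k^{-1}\xi'$ would converge almost surely to a constant, because the law of $\xi'$ has no atoms. This is impossible, so $\xi'=\psi\xi$ almost surely for some isometry $\psi$. By equivariance $\rho(\gamma)=\psi\gamma\psi^{-1}$.

In the last case $\psi^{-1}\xi'$ lies on a round hypersphere, and the mean square distance from $\xi$ to any round hypersphere is at least $c$.
\end{proof}

Set $A=\Ex_x[\eta\otimes\eta]$, $B=\Ex_x[\eta\otimes\theta]$ and $K=I-A$. We have $\tr A=1$, and $K>0$ since there are no atoms. Let $\delta$ be the least eigenvalue of $K$. The other eigenvalues of $K$ are at least $1/2$, and all eigenvalues of $A$ but the largest are at most $\delta$. By Cauchy--Schwarz,
\begin{equation}\label{CS}
B=n^{-1/2}A^{1/2}Z\qquad\text{for some $Z$ with }\|Z\|\leqslant1 .
\end{equation}
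We need a quantitative form of the Besson--Courtois--Gallot inequality.

\begin{lemma}\label{bcg}
For all $x,y$ we have $J:=(n-1)^n|\det B|/\det K\leqslant1-c\,\eps(x)$.
\end{lemma}
\begin{proof}
By \eqref{CS}, $J=\phi(A)|\det Z|$, where
\[
\phi(A)=(n-1)^nn^{-n/2}\sqrt{\det A}\,/\det(I-A).
\]
On non-negative matrices of trace one, $\phi\leqslant1$ with equality only at $I/n$~\cite[Appendix B]{BCG}. Since $\phi\leqslant C\delta^{(n-3)/2}$, it extends continuously by zero to the matrices of rank one. In terms of the eigenvalues, the Hessian of $\log\phi$ at $I/n$ is the negative scalar $n^2/(n-1)^2-n^2/2$. By compactness, $\phi(A)\leqslant1-c|A-I/n|^2$. Hence
\[
1-\det(nA)\leqslant C|A-I/n|^2\leqslant C(1-J),\qquad 1-|\det Z|\leqslant1-J .
\]
Finally, $\min_{\mathcal O}\Ex_x|\eta-\mathcal O\theta|^2=2-2\|B\|_1$, and the trace norm satisfies
$\|B\|_1\geqslant n|\det B|^{1/n}\geqslant\det(nA)\,|\det Z|$.
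\end{proof}

\paragraph{A barycentre map with bounded area dilation}
The usual barycentre may expand areas without bound when the measure is close to two equal atoms. We correct this with the following function.

\begin{lemma}\label{tri}
Let $z$ be the centre of the ideal triangle with vertices $\xi'_0,\xi'_1,\xi'_2$. Put $u(y)=1/\cosh d(y,z)$ and $\eta_i=\nabla b_{\xi_i'}(y)$. Then $|\nabla^ku|\leqslant C_ku$ for all $k$, and
\[
|(\eta_1-\eta_0)\wedge(\eta_2-\eta_0)|\leqslant2\sqrt3\,u,\qquad
\nabla^2u+C\sum_i(I-\eta_i\otimes\eta_i)\geqslant\tfrac12u\,I .
\]
\end{lemma}
\begin{proof}
Let $a_i=|\eta_j-\eta_k|$ for $\{i,j,k\}=\{0,1,2\}$. In the hyperboloid model $z$ is proportional to $\sum a_i^2(y-\eta_i)$. Therefore
\[
u=\frac{\sqrt3\,a_0a_1a_2}{\sum a_i^2},\qquad \nabla u=-u\,m,\qquad\nabla^2u=u\,(2m\otimes m-I),\qquad m=\frac{\sum a_i^2\eta_i}{\sum a_i^2}.
\]
The derivative bounds follow, since $\nabla m=I-m\otimes m$. The wedge product has norm at most $a_0a_1a_2/\max a_i$, which is at most $2\sqrt3\,u$ because $a_i\leqslant2$.

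For a unit vector $v$ let $s^2=\sum(1-\langle v,\eta_i\rangle^2)$. Each $\eta_i$ is within $O(s)$ of $v$ or $-v$. If the three signs do not agree, the exceptional $\eta_i$ has weight $O(s^2)$ in $m$. So for $s$ below some absolute constant $s_0$ we have $\langle m,v\rangle^2\geqslant3/4$, and $\nabla^2u(v,v)\geqslant u/2$. For $s\geqslant s_0$ it suffices to take $C=2s_0^{-2}$.
\end{proof}

\begin{prop}\label{natural}
There are $\eps_0=\eps_0(n)>0$ and a smooth $\rho$-equivariant map $F:\Hn\to\Hn$ such that:
\begin{enumerate}
\item $|\Jac F|\leqslant1-c\,\eps$;
\item where $\eps\leqslant\eps_0$, the differential $dF$ is within $C\sqrt\eps$ of a linear isometry, $|\nabla dF|\leqslant C\sqrt\eps$ and $|\tr\nabla dF|\leqslant C\eps$;
\item $\|{\wedge^2}dF\|\leqslant C$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma~\ref{dist} we may assume $\eps>0$. Let $\lambda=\lambda_0\overline\eps$, with a small constant $\lambda_0=\lambda_0(n)$ to be chosen; until then, all constants are independent of $\lambda_0$. By Lemma~\ref{dist}, $\lambda$ is comparable to $\lambda_0\eps$ and its first two derivatives are $O(\lambda)$. Using three independent copies of $\xi'$, set
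\[
\Psi(x,y)=\Ex_x\,u(y)\in(0,1],\qquad \mathcal B(x,y)=\Ex_x\,b_{\xi'}(y)+\lambda(x)\Psi(x,y).
\]
By Lemma~\ref{tri}, for small $\lambda_0$ we have
\begin{equation}\label{hess}
M:=\nabla_y^2\mathcal B=K+\lambda\nabla_y^2\Psi\geqslant\tfrac12(K+\lambda\Psi I).
\end{equation}
As there are no atoms, $\mathcal B(x,y)\to\infty$ when $y\to\infty$. So $\mathcal B(x,\cdot)$ has a unique minimum $F(x)$, which is smooth and equivariant in $x$. At $y=F(x)$ we have
\begin{equation}\label{crit}
\Ex_x\eta+\lambda\nabla_y\Psi=0 .
\end{equation}
Differentiation gives $M\,dF=L$, where $L=(n-1)B+O(\lambda\Psi)$.

\smallskip
(1) By \eqref{CS}, $\|L\|\leqslant C$ and the second singular value of $L$ is at most $C(\delta+\lambda\Psi)^{1/2}$. Hence \eqref{hess} gives $|\Jac F|\leqslant C(\delta+\lambda\Psi)^{(n-3)/2}$. This is at most $1/2$ if $\delta$ and $\lambda$ are below a suitable $\delta_0(n)$. If $\delta\geqslant\delta_0$, then $dF=(n-1)K^{-1}B+O(\lambda)$, so Lemma~\ref{bcg} gives $|\Jac F|\leqslant1-c\eps+C\lambda_0\eps$. We now fix $\lambda_0$ small enough for (1) to follow.

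\smallskip
(2) Choose $y_0$ and $\mathcal O$ with $\Ex_x|\eta-\mathcal O\theta|^2\leqslant2\eps$ at $y_0$. On $B(y_0,1)$ the form $K$ is within $O(\sqrt\eps)$ of the one obtained when $\xi'$ has law $\nu_{y_0}$. Thus $M\geqslant c$ there, if $\eps_0$ is small. Since $|\nabla_y\mathcal B(x,y_0)|\leqslant C\sqrt\eps$, we get $d(F(x),y_0)\leqslant C\sqrt\eps$.

We can therefore identify the tangent spaces at $x$ and $y=F(x)$ so that $\Ex_x|\eta-\theta|^2\leqslant C\eps$. Then $dF=I+X$ with $X=O(\sqrt\eps)$. All cubic moments of $(\theta,\eta)$ are $O(\sqrt\eps)$, because those of $(\theta,\theta)$ vanish. Moreover $\Ex_x\theta=0$, and $\Ex_x\eta=O(\eps)$ by \eqref{crit}.

Move $x$ along a geodesic with unit velocity $v$. Put $w=dF(v)$, $\theta_v=\langle\theta,v\rangle$, $\eta_w=\langle\eta,w\rangle$, and let $p$ be the density of $\nu_x$. Then
\begin{align*}
p'/p&=-(n-1)\theta_v,& p''/p&=(n-1)(n\theta_v^2-1),\\
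\eta'&=w-\eta_w\eta,& \eta''&=(I-\eta\otimes\eta)w'+(2\eta_w^2-|w|^2)\eta-\eta_ww .
\end{align*}
Differentiating \eqref{crit} twice, we find
\[
M\,\nabla dF(v,v)=-\Ex_x\big[\big(n(n-1)\theta_v^2+2(n-1)\theta_v\eta_w+2\eta_w^2\big)\eta\big]+O(\eps).
\]
This is $O(\sqrt\eps)$. After summing over an orthonormal basis, the coefficient of $\eta$ in the bracket becomes
\[
\text{const}-(n-1)|\theta-\eta|^2+2(n-1)\langle X\theta,\eta\rangle+4\langle X\eta,\eta\rangle+O(\eps).
\]
Each of these terms contributes $O(\eps)$ to the expectation.

\smallskip
(3) By (2) we may assume $\eps\geqslant\eps_0$, so $\lambda\geqslant c$. Then \eqref{hess} gives $\|{\wedge^2}M^{-1}\|\leqslant C/\Psi$. Since $\Ex_x\theta=0$, three independent copies give
\[
Bv\wedge Bv'=\Ex_x\big[\langle\theta_1,v\rangle\langle\theta_2,v'\rangle\,(\eta_1-\eta_0)\wedge(\eta_2-\eta_0)\big].
\]
By Lemma~\ref{tri}, $\|{\wedge^2}B\|\leqslant C\Psi$. Hence $\|{\wedge^2}L\|\leqslant C\Psi$, and (3) follows.
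\end{proof}

\section{The case of empty boundary}\label{empty}

We keep the notation of Section~\ref{bary}, and assume that $\Gamma$ lies in $G=\Iso^+(\Hn)$. Let $N=\Hn/\Gamma$, not yet assumed narrow. Let $F'$ and $\eps'$ be the map and the function associated with $\rho^{-1}$. The map $\Phi=F'\circ F$ commutes with $\Gamma$, so
\[
E=\eps+\eps'\circ F,\qquad D(x)=d(x,\Phi(x)),\qquad\omega=E+\tanh D\leqslant9
\]
are functions on $N$. Proposition~\ref{natural} and the chain rule give
\begin{gather}
|\Jac\Phi|\leqslant1-cE,\qquad\|{\wedge^j}d\Phi\|\leqslant\|{\wedge^2}d\Phi\|^{j/2}\leqslant C\quad(j\geqslant2),\label{P1}\\
|d\Phi|\leqslant C\quad\text{and}\quad|\tr\nabla d\Phi|\leqslant CE\qquad\text{where }E\leqslant\eps_0 .\label{P2}
\end{gather}
We also have
\begin{equation}\label{harnack}
E(x')\leqslant C_t\,E(x)\qquad\text{if }d(x,x')\leqslant t .
\end{equation}
Indeed, if $E(x)\leqslant\eps_0e^{-(n+1)t}$, then $F$ is $C$-Lipschitz on $B(x,t)$ and Lemma~\ref{dist} applies to both summands of $E$. Otherwise \eqref{harnack} holds because $E\leqslant8$.

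For $U\subset N$, let $\partial_tU$ be the set of points at distance at most $t$ from both $U$ and $N\setminus U$. Our main estimate is the following.

\begin{prop}\label{isop}
There is $R=R(n)$ such that $\int_U\omega\leqslant C\int_{\partial_RU}\omega$ for every bounded measurable $U\subset N$.
\end{prop}

Fix $U$ and let $\chi=\overline{1_U}$. This function has compact support in $N$, equals $1_U$ off $\partial_1U$, and satisfies $|\nabla\chi|+|\nabla^2\chi|\leqslant C\,1_{\partial_1U}$. The proposition follows by combining \eqref{P1} with the next two lemmas.

\begin{lemma}
$\int_N\chi\tanh D\leqslant C\int_UE+C\int_{\partial_1U}\omega$.
\end{lemma}
\begin{proof}
At a pair of points at distance $D>0$, the Hessian of the distance function on $\Hn\times\Hn$ takes on $(v,w)$ the value
\[
\frac{\cosh D\,(|v^\perp|^2+|w^\perp|^2)-2\langle v^\perp,w^\perp\rangle}{\sinh D}\geqslant\tanh D\,|v^\perp|^2 .
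\]
Here $\perp$ denotes components normal to the connecting geodesic, compared by parallel transport. By \eqref{P2}, on $\{E<\eps_0\}$ we get $|\nabla D|\leqslant C$ and
\[
\Delta D\geqslant(n-1)\tanh D-CE .
\]
This holds in the sense of distributions across $\{D=0\}$, as one sees by letting $s\to0$ in $\max(D,s)$.

By \eqref{harnack}, $\overline E$ is comparable to $E$ and its first two derivatives are $O(E)$. Let $\phi$ be a smooth cutoff equal to $1$ near $0$, with support so small that $\chi'=\chi\,\phi(\overline E)$ is supported in $\{E<\eps_0\}$. Then $0\leqslant\chi-\chi'\leqslant C\chi E$ and
\[
|\nabla\chi'|+|\Delta\chi'|\leqslant C(E\,1_U+1_{\partial_1U}).
\]
Test the inequality against $\chi'$, and conclude from
\[
\int D\,\Delta\chi'=\int\min(D,1)\Delta\chi'-\int_{D>1}\langle\nabla\chi',\nabla D\rangle\leqslant C\int(|\nabla\chi'|+|\Delta\chi'|)\tanh D .\qedhere
\]
\end{proof}

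\begin{lemma}\label{flux}
$\int_N\chi\,(1-|\Jac\Phi|)\leqslant C\int_{\partial_RU}\omega$.
\end{lemma}
\begin{proof}
We construct on $N$ a Borel function $q$ with values in $[0,1]$ and a locally bounded $(n-1)$-form $\beta$ such that, for $\Omega=(1-q)\vol$,
\begin{equation}\label{goal}
d\beta=\Phi^*\Omega-\Omega\ \text{ weakly},\qquad\int_Nq\leqslant C\int_{\partial_RU}\omega,\qquad|\beta|\leqslant C\omega\ \text{ on }\partial_1U .
\end{equation}
This suffices, since testing against $\chi$ gives $\int\chi(1-|\Jac\Phi|)\leqslant\int q+\int|d\chi||\beta|$.

\smallskip
\emph{Step 1: data depending only on $n$.}
Fix an oriented totally geodesic $4$-plane $P\ni o$, its nearest-point projection $\pi$, and its closed unit neighbourhood $T$. Fix a torsion-free cocompact lattice $\Lambda<\Iso^+(P)$, acting on $\Hn=P\times\pi^{-1}(o)$ through the first factor. Let $\tau$ be the pull-back of a non-negative bump $(n-4)$-form of integral one on the second factor, supported in $T$. For $n=4$ this means $\tau=1$.

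For $a\in\Lambda$ let $B_a=B(ao,r)$. Here $r$ is so large that there is a $\Lambda$-equivariant family of smooth functions $\phi_a$, compactly supported in $B_a$, with $\sum\phi_a=1$ near $T$. Put $R=r+1$.

Let $\calH$ be the Hilbert space of closed self-dual $L^2$ $2$-forms on $P$. By conformal invariance it contains the constant self-dual forms of the ball model, so it is non-zero. Its elements are harmonic, so their derivatives at a point are bounded by their $L^2$ norm on the unit ball about it. For a closed subspace $V$ with orthonormal basis $(\alpha_i)$ we have
\[
\sum\alpha_i\wedge\alpha_i=k_V\vol_P,\qquad k_V=\sum|\alpha_i|^2,
\]
and $k_V+k_{V^\perp}=k_\calH$ is a positive constant. We regard forms on $P$ as forms on $\Hn$ by means of $\pi^*$.

For a closed form $\mu$ on $\Hn$, integration along the geodesic homotopy between the two projections of $\Hn\times\Hn$ gives a form $\mathcal I\mu$ with $d\,\mathcal I\mu=\mathrm{pr}_2^*\mu-\mathrm{pr}_1^*\mu$. The formula for normal Jacobi fields shows that
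\begin{equation}\label{homot}
|\mathcal I\mu|(x,y)\leqslant C\int_{[x,y]}|\mu|,\qquad
|\mathcal I\mu|(x,y)\leqslant C\tanh d(x,y)\,\sup|\mu|\ \text{ if }\deg\mu=2 .
\end{equation}

\emph{Step 2: bounded primitives.}
Let $\iota(x)=(x,\Phi(x))$, and put $\vartheta_\alpha=\iota^*\mathcal I\alpha$ for $\alpha\in\calH$. By \eqref{P1}, the form $d\vartheta_\alpha=\Phi^*\alpha-\alpha$ is bounded by $C\|\alpha\|$ everywhere. By \eqref{P2} and \eqref{homot},
\begin{equation}\label{good}
|\vartheta_\alpha|\leqslant C\|\alpha\|\tanh D\qquad\text{where }E\leqslant\eps_0 .
\end{equation}
Elsewhere we have no bound on $\vartheta_\alpha$, and we correct it by an exact form.

By \eqref{harnack} there is $\eps_1=\eps_1(n)>0$ such that $E(x)<\eps_1$ implies $E\leqslant\eps_0$ on $B(x,3r)$. Let $\mathcal A=\{x\in\partial_RU:E(x)\geqslant\eps_1\}$. This set is compact in $N$, and
\begin{equation}\label{badvol}
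\vol_N(\mathcal A)\leqslant C\int_{\partial_RU}\omega .
\end{equation}
Call $a\in\Lambda$ \emph{active} if $ao\in\mathcal A$. An \emph{edge} is a pair $(a,b)$ of active elements with $B_a\cap B_b\neq\emptyset$. Define
\[
\ell_{ab}(\alpha)=\int_{[ao,bo]}\vartheta_\alpha,\qquad V=\bigcap_{\text{edges}}\ker\ell_{ab},
\]
\[
u_a(x)=\int_{[ao,x]}\vartheta_\alpha,\qquad\vartheta'_\alpha=\vartheta_\alpha-d\sum_{a\text{ active}}\phi_au_a .
\]
We claim that
\begin{equation}\label{prim}
|\vartheta_\alpha'|\leqslant C\omega\|\alpha\|\quad\text{on }T\cap\partial_1U,\qquad\text{for }\alpha\in V .
\end{equation}
Take $\|\alpha\|=1$. The cone formula of the Poincar\'e lemma gives $|\vartheta_\alpha-du_a|\leqslant C\sup|d\vartheta_\alpha|\leqslant C$ on $B_a$. Let $x\in T\cap\partial_1U$, and consider the boundedly many $a$ with $x\in B_a$. For each of them $ao\in\partial_RU$.

If none is active, then $\vartheta'_\alpha=\vartheta_\alpha$ at $x$ and \eqref{good} applies. Otherwise $E(x)\geqslant c$ by \eqref{harnack}, so it is enough to bound $\vartheta'_\alpha(x)$ by a constant. If one of these elements is inactive, then \eqref{good} holds on all the balls $B_a\ni x$, and bounds $\vartheta_\alpha$, $u_a$ and $du_a$. If all are active, fix one of them, $b$. At $x$ we then have
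\[
\vartheta'_\alpha=\sum_a\phi_a(\vartheta_\alpha-du_a)-\sum_a(u_a-u_b)\,d\phi_a .
\]
Since $\ell_{ab}(\alpha)=0$, the number $u_a(x)-u_b(x)$ is the integral of $d\vartheta_\alpha$ over a geodesic triangle, so it is bounded. This proves \eqref{prim}.

For an orthonormal basis $(\alpha_i)$ of $V$, set
\begin{equation}\label{beta}
\Omega_1=k_V\vol_P\wedge\,\tau,\qquad
\beta_1=\sum_i\vartheta'_{\alpha_i}\wedge(\Phi^*\alpha_i+\alpha_i)\wedge\tau+\Phi^*(k_V\vol_P)\wedge\iota^*\mathcal I\tau .
\end{equation}
The maps $\alpha\mapsto\alpha,\Phi^*\alpha,\vartheta'_\alpha$ are continuous from $\calH$ to smooth forms. So the sum converges locally smoothly and does not depend on the basis. Differentiating, we get $d\beta_1=\Phi^*\Omega_1-\Omega_1$.

For $g\in G$, let $V_g,\Omega_g,\beta_g$ be obtained by the same construction from $g^{-1}\Phi g$ and $g^{-1}\mathcal A$. They depend measurably on $\Gamma g$. Replacing $g$ by $ga$, with $a\in\Lambda$, pulls them back by $a$.

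\smallskip
\emph{Step 3: the mean codimension of $V_g$.}
Let $\mathcal D$ be a fundamental domain for $\Lambda$ in $P$. We show that
\begin{equation}\label{codim}
\int_{\Gamma\backslash G}\int_{\mathcal D}k_{V_g^\perp}\ dg\leqslant C\vol_N(\mathcal A).
\end{equation}
Let $\mathcal L_g:\calH\to\ell^2(\Lambda\times\Lambda)$ have coordinates $\ell_{ab}$ on the edges and $0$ elsewhere. Each $\ell_{ab}$ is an integral over a singular square with a corner at $ao$. Since $\mathcal A$ is compact in $N$, these squares have uniformly bounded area and diameter. So $\mathcal L_g$ is bounded; its norm plays no role.

Let $W_g$ be the partial isometry in the polar decomposition of $\mathcal L_g$. It is the strong limit of $\mathcal L_g(\mathcal L_g^*\mathcal L_g+s)^{-1/2}$ as $s\to0$, hence is measurable in $g$. Put $w^g_{a,b}=W_g^*\delta_{(a,b)}\in\calH$. These vectors have norm at most one and vanish unless $(a,b)$ is an edge. As $W_g^*W_g$ is the projection onto $V_g^\perp$, we have pointwise
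\[
k_{V_g^\perp}=\sum_{a,b}|w^g_{a,b}|^2 .
\]
Moreover $a^*w^g_{a,b}=w^{ga}_{1,a^{-1}b}$. By right invariance of Haar measure, the left side of \eqref{codim} equals
\[
\int_{\Gamma\backslash G}\sum_{a,b}\int_{a^{-1}\mathcal D}|w^g_{1,b}|^2\,dg=\int_{\Gamma\backslash G}\sum_b\|w^g_{1,b}\|^2\,dg .
\]
The last integrand is at most $C$, and it vanishes unless $go\in\mathcal A$. This gives \eqref{codim}.

\smallskip
\emph{Step 4: averaging.}
Normalize Haar measure so that the $G$-invariant form $\int_{G/\Lambda}g_*(k_\calH\vol_P\wedge\,\tau)\,dg$ equals $\vol$. Define
\[
\Omega=\int_{G/\Lambda}g_*\Omega_g\,dg,\qquad\beta=\int_{G/\Lambda}g_*\beta_g\,dg .
\]
At a point $x$, only those $g$ contribute for which $gT$ meets $[x,\Phi(x)]$. Locally in $x$, they lie in a compact subset of $G/\Lambda$. Hence $\Omega$ and $\beta$ are locally bounded and $\Gamma$-invariant, and $d\beta=\Phi^*\Omega-\Omega$ weakly. We have $\Omega=(1-q)\vol$ with $0\leqslant q\leqslant1$. By unfolding, $\int_Nq$ is the left side of \eqref{codim}, so \eqref{badvol} gives the second assertion in \eqref{goal}.

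It remains to bound $\beta$ at $x\in\partial_1U$. By \eqref{prim}, \eqref{P1} and Cauchy--Schwarz in $i$, the sum in \eqref{beta} is at most $C\omega\,1_T$. Its average is therefore at most $C\omega(x)$.

The last term in \eqref{beta} vanishes for $n=4$. For $n\geqslant5$ it is the pull-back by $\iota$ of a form of degree at least $4$ in the second variable. Put $y=\Phi(x)$. We use \eqref{P1}, \eqref{homot} and $|d\pi|=1/\cosh d(\cdot,P)$ to bound its average by $C\int_0^{D(x)}j(s)\,ds$, where
\[
j(s)=\int_{\{g\Lambda\,:\,z\in gT\}}\cosh^{-4}d(y,gP)\,dg,\qquad d(y,z)=s .
\]
This depends only on $s$, so we may average over $y=z\cosh s+v\sinh s$, with $v$ a unit vector at $z$, in the hyperboloid model. If $\mathbf n$ is a unit vector orthogonal to $gP$, then
\[
\cosh^2d(y,gP)\geqslant1+\big(\langle z,\mathbf n\rangle\cosh s+\langle v,\mathbf n\rangle\sinh s\big)^2 .
\]
The linear form $v\mapsto\langle v,\mathbf n\rangle$ has norm at least one, so its distribution has density at most $C$. Thus $j(s)\leqslant C\min(1,1/\sinh s)$, and the average is at most $C\tanh D(x)$. This completes \eqref{goal}.
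\end{proof}

Proposition~\ref{isop} is now proved. With Lemma~\ref{dist} it gives the following, which is needed in Section~\ref{bdry}.

\begin{cor}\label{cheeger}
If $\Gamma'$ preserves a hyperplane, then $\vol U\leqslant C\vol\partial_RU$ for every bounded measurable $U\subset N$.
\end{cor}

\paragraph{Using narrowness}
Let $C_0$ be the larger of the constants in Proposition~\ref{isop} and Corollary~\ref{cheeger}. We set
\[
c_n=\min\Big\{1,\ \frac{\log(1+1/C_0)}{2R}\Big\}.
\]

\begin{lemma}\label{narrow}
Let $N$ be narrow with empty boundary, let $w\geqslant0$ be a bounded measurable function on $N$, and let $a\geqslant0$. If $\int_Uw\leqslant C_0\int_{\partial_RU}w+a$ for all bounded measurable $U$, then $\int_Nw\leqslant2a$.
\end{lemma}
\begin{proof}
Suppose $\gr(N)<c_n$, and put $W(t)=\int_{B(x_0,t)}w-a$. Taking $U=B(x_0,t+R)$ gives $W(t+2R)\geqslant(1+1/C_0)W(t)$. If $W$ were ever positive, we would get $\gr(N)\geqslant c_n$.

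Suppose $N$ is recurrent. Let $\osc v(x)$ denote the oscillation of $v$ on the closed $R$-ball about $x$. For a continuous compactly supported $v:N\to[0,1]$, integrate the hypothesis over the superlevel sets of $v^2$:
\[
\int v^2w\leqslant C_0\int\osc(v^2)\,w+a\leqslant2C_0\int(v+\osc v)\osc v\cdot w+a .
\]
Absorbing the mixed term, we get $\int v^2w\leqslant2a+C\sup w\int(\osc v)^2$. Take $v=\overline{\chi_k}$. The Poincar\'e inequality on balls of radius $R+1$ in $\Hn$, integrated over $N$, gives $\int(\osc v)^2\leqslant C\int|d\chi_k|^2$. This tends to zero.
\end{proof}

\begin{teo}\label{core}
If $N=\Hn/\Gamma$ is narrow, then the limit set of $\Gamma$ is $\partial\Hn$, and every injective homomorphism $\Gamma\to\Iso(\Hn)$ with discrete image is a conjugation.
\end{teo}
\begin{proof}
If the limit set were smaller, a half-space would embed in $N$, so $\gr(N)=n-1$. Nor could $N$ be recurrent, because on the rays normal to the boundary of the half-space every compactly supported $\chi$ satisfies $\chi(0)^2\leqslant C\int_0^\infty|\chi'(t)|^2\cosh^{n-1}t\,dt$.

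In particular $\Gamma$ and its image are non-elementary. Proposition~\ref{isop} and Lemma~\ref{narrow} give $\omega=0$. Hence $\eps=0$, and Lemma~\ref{dist} applies.
\end{proof}

\section{The case of non-empty boundary}\label{bdry}

For $N=\widetilde N/\Gamma$, let $r_S$ be the reflection in the face $S$. These reflections generate a free product $\mathcal W$ of groups of order two, with fundamental domain $\widetilde N$. The group $\widehat\Gamma=\mathcal W\rtimes\Gamma$ is discrete. If $\partial N\neq\emptyset$, its orientation-preserving subgroup $\widehat\Gamma^+$ uniformizes the double of $N$. The double of a narrow manifold is narrow: cutoff functions can be reflected, and volumes of balls at most double.

\begin{lemma}\label{double}
If $N$ is narrow, then $\widehat\Gamma$ has limit set $\partial\Hn$ and trivial centralizer, and every injective homomorphism $\rho:\widehat\Gamma\to\Iso(\Hn)$ with discrete image is a conjugation.
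\end{lemma}
\begin{proof}
By Theorem~\ref{core}, $\widehat\Gamma^+$ has full limit set, hence trivial centralizer, and we may assume that $\rho$ is the identity on it. Then $\gamma^{-1}\rho(\gamma)$ centralizes $\widehat\Gamma^+$ for every $\gamma\in\widehat\Gamma$.
\end{proof}

\paragraph{Isomorphisms respecting the peripheral subgroups}
Write $N_i=\widetilde N_i/\Gamma_i$, with $N_1$ narrow. A $\varphi$-equivariant injection $j$ from the faces of $\widetilde N_1$ to those of $\widetilde N_2$ extends $\varphi$ to an injection $\widehat\Gamma_1\to\widehat\Gamma_2$, by $r_S\mapsto r_{j(S)}$. Lemma~\ref{double} then gives an isometry $\psi$ with
\begin{equation}\label{faces}
\psi\gamma\psi^{-1}=\varphi(\gamma),\qquad\psi(S)=j(S).
\end{equation}

\begin{lemma}\label{distinct}
Distinct faces of $\widetilde N_1$ have distinct stabilizers.
\end{lemma}
\begin{proof}
Suppose $H_S=H_{S'}$ with $S\neq S'$. The hyperplane $S''=r_S(S')$ lies beyond $S$ and is $H_S$-invariant. Enlarge $\widetilde N_1$ by replacing each face $\gamma S$ with $\gamma S''$. Apply \eqref{faces} to the identity of $\Gamma_1$ and the resulting bijection $j$ of faces.

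For a face $Y\neq S$, every segment from $j(S)$ to $j(Y)$ contains a strictly shorter one from $S$ to $Y$. As $\psi$ preserves distances, $j(S)$ and $j(Y)$ have no common perpendicular. So they share an ideal point, which also lies on $S$ and $Y$. Thus all faces pass through the unique common ideal point of $S$ and $S''$. Then $\widehat\Gamma_1$ fixes this point, contrary to Lemma~\ref{double}.
\end{proof}

We can now prove case (2) of Theorem~\ref{main}. Choose $j$ equivariantly so that $j(S)$ has stabilizer $\varphi(H_S)$. It is injective by Lemma~\ref{distinct}. By \eqref{faces} we may assume that $\varphi$ is the identity and that every face of $\widetilde N_1$ is a face of $\widetilde N_2$.

Since $\widehat\Gamma_1$ has full limit set, $\widetilde N_1$ does not have exactly one face. Hence $\widetilde N_1$ and $\widetilde N_2$ lie on the same side of each face of $\widetilde N_1$, and $\widetilde N_2\subset\widetilde N_1$. If $\widetilde N_2$ had a further face, the open half-space beyond it would miss $\widehat\Gamma_1\cdot\widetilde N_2$. This again contradicts fullness of the limit set. So $\widetilde N_1=\widetilde N_2$, and $\varphi$ is geometric.

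\paragraph{Recognizing the peripheral subgroups}
Case (1) of Theorem~\ref{main} reduces to case (2) by the following result.

\begin{prop}
Under assumption (1) of Theorem~\ref{main}, the image of every peripheral subgroup is peripheral.
\end{prop}
\begin{proof}
Let $\Sigma$ be a component of $\partial N_1$, and let $\calP$ be the set of faces covering it. It has more than one element. Otherwise $\Gamma_1$ would be peripheral, and $\widetilde N_1$ would have a single face by Remark~\ref{inter}.

\smallskip
\emph{Step 1: walls.}
Let $p$ be a cusp point of a face in $\calP$. Its stabilizer in the peripheral subgroup is virtually $\mathbb Z^{n-2}$, with $n-2\geqslant2$. So the image of this stabilizer is parabolic, with fixed point $p'$. Distinct points $p$ give distinct points $p'$, since $\varphi$ preserves the property of being virtually abelian.

By Bieberbach's theorem, the image acts cocompactly on an affine hyperplane of a horosphere at $p'$. The quotient is homotopy equivalent to a cusp section of $\Sigma$, hence is orientable. Therefore all parallel hyperplanes are invariant too. One of the corresponding hyperplanes of $\Hn$ meets $\widetilde N_2$. The intersection is convex and invariant, so it contains an $(n-1)$-dimensional horoball at $p'$.

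Choose a smooth map $\Sigma\to N_2$ inducing $\varphi$ which sends each cusp to the quotient of such a horoball, by the product of a homotopy equivalence of cusp sections with the identity of a ray. The cusp groups in $\Gamma_2$ contain translations, so this map is proper. It lifts to equivariant proper maps $F_S:S\to\widetilde N_2$, $S\in\calP$. Their images $W_S$, the \emph{walls}, form a locally finite family. By the Margulis lemma, there are disjoint equivariant horoballs $O_p\subset\Hn$ at the points $p'$ such that $O_p$ meets only the walls of the at most two faces through $p$, each in a hyperplane.

Intersection numbers modulo $2$ with $F_S$ define a locally constant function $u_S:\Hn\setminus W_S\to\{0,1\}$, unique up to exchanging its values. Fix a point $y_0$ lying on no wall.

\smallskip
\emph{Step 2: every other face lies on one side of a wall.}
Let $S\in\calP$, and let $S'\neq S$ be any face of $\widetilde N_1$. Remove disjoint cusp horoballs from $S'$ to obtain a cocompact set $S'_0$. Take a continuous $H_{S'}$-equivariant map $f:S_0'\to\Hn$ with $f(x_0)=y_0$ for some $x_0$.

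The image of a compact fundamental domain meets finitely many walls. Hence $f^{-1}(W_S)$ is cocompact under $H_S\cap H_{S'}$, and is empty except for finitely many $H_{S'}$-orbits of $S$. By Remark~\ref{inter} it lies in a closed set $O\subset S'$ which is a ball, or a horoball at a common cusp point. The set $S_0'\setminus O$ is connected, because a horosphere of dimension $n-2\geqslant2$ is not disconnected by a round ball. Let $u_S(S')$ be the value of $u_S\circ f$ on it.

This is also the eventual value of $u_S(\varphi(h)^ky)$, for any loxodromic $h\in H_{S'}$ and any $y$. Indeed the faces $h^{-k}S$ are distinct, so their walls eventually miss $[y_0,y]$. Moreover, for fixed $S'$,
\begin{equation}\label{finite}
u_S(S')=u_S(y_0)\quad\text{for all but finitely many }S\in\calP .
\end{equation}
In fact, failure for $hS$ with $h\in H_{S'}$ forces $h^{-1}x_0\in S_0'\cap O$. This set is cocompact under $H_S\cap H_{S'}$, which leaves finitely many possibilities for $hS$.

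\smallskip
\emph{Step 3: the walls define a tree.}
Say that $S$ \emph{separates} $S'$ from $S''$ if $u_S(S')\neq u_S(S'')$. We claim that, for distinct $S,S',S''\in\calP$, it cannot happen that $S$ separates $S'$ from $S''$ and $S'$ separates $S$ from $S''$.

By the cocompactness argument of Step 2 and the choice of the $O_p$, the sets $F_S^{-1}(W_{S'})$ and $F_{S'}^{-1}(W_S)$ lie in balls, or in horoballs at a common cusp point $p$. So there is a closed set $Z\subset\Hn$, a ball or a horoball at $p'$, such that $u_{S'}=u_{S'}(S)$ near $W_S\setminus Z$ and $u_S=u_S(S')$ near $W_{S'}\setminus Z$. For loxodromic $h\in\Gamma_1$ the points $\varphi(h)^ky$ eventually leave $Z$, because $\varphi(h)$ does not fix $p'$. In particular $W_S\not\subset Z$.

The open set $\{u_S\neq u_S(S')\}\cap\{u_{S'}\neq u_{S'}(S)\}$ has frontier in $Z$ and misses $W_S$. Since $\Hn\setminus Z$ is connected, it lies in $Z$. Taking $h\in H_{S''}$ proves the claim.

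For $S\neq S'$, write $(S,i)<(S',i')$ if $u_S(S')\neq i$ and $u_{S'}(S)=i'$. By the claim this is a partial order on $\calP\times\{0,1\}$. It is reversed by exchanging sides. For $S\neq S'$, exactly one choice of $i,i'$ gives $(S,i)<(S',i')$. By \eqref{finite}, intervals are finite. An ordered set with these properties is the set of oriented edges of a tree~\cite[Theorem 2.1]{Du}.

So $\Gamma_1$ acts on a tree with edge set $\calP$, in which separation has its usual meaning. Let $S'\notin\calP$ be a face. By \eqref{finite} and equivariance, $H_{S'}$ has bounded orbits in the tree. It preserves no edge by Remark~\ref{inter}, so it fixes a vertex $v(S')$, which we choose equivariantly. For $S'\in\calP$, let $v(S')$ be either endpoint of $S'$.

\smallskip
\emph{Step 4: no edge separates two others.}
For vertices $v,v'$ joined by the edges $S_1,\dots,S_k$, put $w(v,v')=r_{S_1}\cdots r_{S_k}$. Then
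\[
w(v,v')\,w(v',v'')=w(v,v''),\qquad w(\gamma v,\gamma v')=\gamma\,w(v,v')\,\gamma^{-1}.
\]
Hence, for any vertex $v_0$, the formulas
\[
\sigma(\gamma)=w(v_0,\gamma v_0)\,\gamma,\qquad\sigma(r_{S'})=w(v_0,v(S'))\,r_{S'}\,w(v(S'),v_0)
\]
define an endomorphism of $\widehat\Gamma_1$, independent of the choice of endpoints. By induction on the distance, $\sigma(w(v_0,v))=w(v,v_0)$. So $\sigma^2$ is the identity, and by Lemma~\ref{double} $\sigma$ is conjugation by an isometry $\psi$.

Suppose that $S_0,S_1,S_2$ are consecutive edges of a geodesic in the tree, and take $v_0$ between $S_0$ and $S_1$. Then $\psi$ preserves the hyperplanes $S_0$ and $S_1$, and sends $S_2$ to $r_{S_1}(S_2)$. But $S_0$ and $S_2$ lie on the same side of $S_1$ in $\Hn$, while $S_0$ and $r_{S_1}(S_2)$ do not. This is a contradiction.

We may therefore normalize $u_S$ by $u_S(S')=0$ for all $S'\in\calP\setminus\{S\}$. The sets $Y_S=\{u_S=1\}$ then form an equivariant family. It is locally finite, by \eqref{finite} and local finiteness of the walls.

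\smallskip
\emph{Step 5: $Y_S$ is not contained in $\widetilde N_2$.}
Suppose it is. Let $Q=\Hn/\varphi(H_S)$, and let $Y,W\subset Q$ be the images of $Y_S,W_S$. Let $N'$ be the double of $N_2$, or $N_2$ itself if $\partial N_2=\emptyset$. Under the covering $Q\to N'$, bounded sets have bounded preimage in $Y$.

The multiplicity of $Y\to N'$ is $m=\sum_{S\in\calP}u_S$ on $N_2$, and zero elsewhere. The sum $\sum u_S$ is locally bounded, is locally constant off the walls, and varies by at most $2$ on each $O_p$. Since the walls are cocompact outside the $O_p$, the function $m$ is bounded. The $R$-neighbourhood of $W$ has finite volume $a$. Applying Corollary~\ref{cheeger} in $Q$ to the part of $Y$ over a bounded set $U\subset N'$, we get
\[
\int_Um\leqslant C_0\int_{\partial_RU}m+C_0a .
\]
By Lemma~\ref{narrow}, $Y$ has finite volume.

If $\Sigma$ has a cusp, then $Y$ contains half of a cusp of rank $n-2$, whose volume is infinite. If $\Sigma$ is closed, then $Y$ is unbounded, because $[\Sigma]\neq0$ in $H_{n-1}(Q;\mathbb Z/2)$. Having finite volume and compact frontier, $Y$ contains a cusp of rank $n-1$ by the thick-thin decomposition. But $H_S$ contains no $\mathbb Z^{n-1}$. Both cases are impossible.

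\smallskip
\emph{Conclusion.}
Since $W_S\subset\widetilde N_2$, the set $Y_S$ contains the open half-space beyond some face of $\widetilde N_2$. The stabilizer $H'$ of that face permutes the finitely many $S\in\calP$ with this property. So a finite-index subgroup of $H'$ lies in $\varphi(H_S)$.

By symmetry, $\varphi^{-1}(H')$ contains a finite-index subgroup of some peripheral subgroup of $\Gamma_1$, which must be $H_S$ by Remark~\ref{inter}. Thus $\varphi(H_S)$ and $H'$ are commensurable. By the same remark each is its own commensurator in $\Gamma_2$, so they are equal.
\end{proof}

\paragraph{Counterexamples}
The bound $n\geqslant4$ is sharp, and narrowness cannot be replaced by Sullivan's growth condition.

\begin{prop}\label{counter}
In each of the following classes there is a hyperbolic manifold $N$, without boundary or cusps, such that $\pi_1(N)$ has a non-geometric automorphism:
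\begin{enumerate}
\item recurrent $3$-manifolds of linear volume growth;
\item $n$-manifolds with $\gr(N)<n-1$ which regularly cover a closed manifold, for any $n\geqslant4$.
\end{enumerate}
\end{prop}
\begin{proof}
For (1), take the infinite cyclic cover given by the fibration of a closed hyperbolic $3$-manifold fibring over the circle~\cite{Th}. Let $a,b$ be the first two standard generators of the fibre group.

For (2), a cocompact lattice has a non-trivial free normal subgroup~\cite{De}, which is necessarily non-abelian. The corresponding cover has growth rate below $n-1$, as does every regular cover other than the universal one~\cite{Sa}. Let $a,b$ be two elements of a free basis.

In both cases there is an automorphism sending $b$ to $ba$ and fixing the other generators. An isometry $\psi$ of $\Hn$ inducing it would commute with the non-elementary group $\langle a,bab^{-1}\rangle$, and so would fix a point. The distinct elements $\psi^kb\psi^{-k}=ba^k$ would then form a bounded set, contradicting discreteness.
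\end{proof}

\begin{rem}
We have not determined the best value of $c_n$. Nor do we know whether condition (2) of Theorem~\ref{main} is automatic for two narrow manifolds with boundary components of infinite volume.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BCG} \textsc{G.~Besson, G.~Courtois, S.~Gallot}, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. \textbf{5} (1995), 731--799.

\bibitem{BKM} \textsc{M.~Bonk, B.~Kleiner, S.~Merenkov}, \emph{Rigidity of Schottky sets}, Amer. J. Math. \textbf{131} (2009), 409--443.

\bibitem{Bo} \textsc{L.~Bowen}, \emph{Cheeger constants and $L^2$-Betti numbers}, Duke Math. J. \textbf{164} (2015), 569--615.

\bibitem{BB} \textsc{J.~Brock, K.~Bromberg}, \emph{Geometric inflexibility and $3$-manifolds that fiber over the circle}, J. Topol. \textbf{4} (2011), 1--38.

\bibitem{CG} \textsc{J.~Cheeger, M.~Gromov}, \emph{$L_2$-cohomology and group cohomology}, Topology \textbf{25} (1986), 189--215.

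\bibitem{De} \textsc{T.~Delzant}, \emph{Sous-groupes distingu\'es et quotients des groupes hyperboliques}, Duke Math. J. \textbf{83} (1996), 661--682.

\bibitem{DE} \textsc{A.~Douady, C.J.~Earle}, \emph{Conformally natural extension of homeomorphisms of the circle}, Acta Math. \textbf{157} (1986), 23--48.

\bibitem{Du} \textsc{M.J.~Dunwoody}, \emph{Accessibility and groups of cohomological dimension one}, Proc. London Math. Soc. (3) \textbf{38} (1979), 193--215.

\bibitem{Fr} \textsc{R.~Frigerio}, \emph{Hyperbolic manifolds with geodesic boundary which are determined by their fundamental group}, Topology Appl. \textbf{145} (2004), 69--81; \texttt{math/0306398}.

\bibitem{Fr2} \textsc{R.~Frigerio}, \emph{Commensurability of hyperbolic manifolds with geodesic boundary}, Geom. Dedicata \textbf{118} (2006), 105--131.

\bibitem{McM} \textsc{C.T.~McMullen}, \emph{Renormalization and $3$-manifolds which fiber over the circle}, Ann. of Math. Stud. 142, Princeton Univ. Press, 1996.

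\bibitem{Sa} \textsc{A.~Sambusetti}, \emph{Asymptotic properties of coverings in negative curvature}, Geom. Topol. \textbf{12} (2008), 617--637.

\bibitem{Su} \textsc{D.~Sullivan}, \emph{On the ergodic theory at infinity of an arbitrary discrete group of hyperbolic motions}, in ``Riemann surfaces and related topics'', Ann. of Math. Stud. 97, Princeton Univ. Press, 1981, 465--496.

\bibitem{Th} \textsc{W.P.~Thurston}, \emph{Three-dimensional manifolds, Kleinian groups and hyperbolic geometry}, Bull. Amer. Math. Soc. (N.S.) \textbf{6} (1982), 357--381.

\bibitem{Zi} \textsc{R.J.~Zimmer}, \emph{Ergodic theory and semisimple groups}, Monographs in Mathematics 81, Birkh\"auser, 1984.

\end{thebibliography}
\end{document}
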